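# $C^0$-rigidity of smooth distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the diffeomorphisms preserving an arbitrary smooth distribution on a manifold form a closed subgroup of the diffeomorphism group in the compact-open topology. This extends the rigidity theorem of Eliashberg and Gromov from contact structures to all Pfaffian systems of constant rank.

## Introduction

A celebrated theorem of Eliashberg [E] and Gromov [Gr1] says that a diffeomorphism which is a uniform limit of symplectic diffeomorphisms is symplectic. The same holds for contact diffeomorphisms. A complete proof was given by Müller and Spaeth [MS], and Müller [M] treated embeddings. In both cases a condition on first derivatives survives a limit in which the derivatives need not converge.

Recall that a *distribution* on a manifold $M$ is a smooth subbundle $D\subset TM$. It is natural to ask for which $D$ the group $\mathrm{Diff}(M,D)$ of diffeomorphisms preserving $D$ is $C^0$-closed in $\mathrm{Diff}(M)$. The answer is known to be positive for:

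1. integrable distributions, where it is elementary;
2. contact structures [MS], [M];
3. distributions which are equivalent to a parabolic geometry, by a theorem of Frances and Melnick [FM].

Joksimović [J] proved the analogous statement for Poisson structures. To our knowledge, the question for general distributions has remained open.

In this paper we answer it for all distributions (Theorem 4.7):

*If smooth open embeddings $\varphi_k:M\to\tilde M$ carry a distribution $D$ to a distribution $\tilde D$, and converge uniformly on compact sets to a smooth open embedding $\varphi$, then $\varphi$ carries $D$ to $\tilde D$.*

No assumption is made on the rank or the growth vector, and $D$ need not be analytic or homogeneous.

The general case presents two difficulties. First, there is no Darboux theorem, and the symmetry algebra may be infinite-dimensional without being a contact algebra. Second, the lifts of the $\varphi_k$ to the annihilator $D^\perp\subset T^*M$ preserve the Liouville form but need not converge. Hence the Eliashberg–Gromov theorem cannot be applied to them.

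The main idea is to prove a stronger statement which is suited to induction. Normalize the limit to be the identity. We show that, over a suitable open set, every covector of the annihilator is a limit of covectors of the annihilator which are almost fixed by the lifts.

The induction is governed by the characteristic variety of the symmetry equations. Its involutivity [GQS], [Ga] leads to a trichotomy (Theorem 3.3). A distribution without Cauchy characteristics is of finite type, or can be reduced to a smaller distribution, or splits off a real or complex contact summand. Rank one elements play here the role they have in Tanaka's finiteness criterion [T], [DR], and the second alternative is a form of de-prolongation (cf. [K]). When the process stops, all uncontrolled directions become momentum directions in a cotangent bundle. There we argue with wave fronts, in the spirit of [E] and [Gu].

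The paper is organized as follows. Section 1 deals with symmetry equations and with the finite type case. Section 2 contains the symplectic argument. In Section 3 we prove the trichotomy, and in Section 4 the main theorem and its corollaries.

Throughout, "smooth" means $C^\infty$, and $\lambda$ denotes the Liouville form of a cotangent bundle.

## 1. General results on invariant distributions

Let $U\subset\mathbb R^n$ be open, and let $\psi_k:U\to\mathbb R^n$ be smooth embeddings converging to the inclusion uniformly on compact sets. By a degree argument, every compact subset of $U$ lies in $\psi_k(U)$ for large $k$, and $\psi_k^{-1}$ also converges to the identity. To *shrink* means to replace $U$ by a non-empty open subset. To *localize* means to shrink and pass to a subsequence.

From now on a distribution is a smooth complex subbundle $F\subset T_{\mathbb C}U$. It is *real* if $F=\bar F$, and is then identified with a subbundle of $TU$. A *foliation* is a real involutive distribution.

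We call $F$ *invariant* if there is a distribution $F'$, its *partner*, such that
$$d\psi_k(F_x)=F'_{\psi_k(x)}\qquad\text{whenever } x,\psi_k(x)\in U .$$
We do not assume that $F'=F$. After shrinking, any relation between invariant distributions holds also between their partners, since it is transported by a single $\psi_k$.

The Lie bracket induces the *Levi tensor* $L_F:\Lambda^2F\to T_{\mathbb C}U/F$. Its kernel $C(F)$ is the involutive distribution of *Cauchy characteristics*. We write $\hat F$ for the involutive hull of $F$. We always shrink so that the sums, intersections, kernels and hulls that we use have constant rank. These operations preserve invariance.

**Lemma 1.1.** *If $G$ is an invariant foliation, then $G'=G$. After localizing, the $\psi_k$ induce embeddings of the leaf space which converge to the identity. An invariant distribution $F$ with $[G,F]\subset F+G$ induces an invariant distribution on the leaf space.*

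**Proof.** If $u$ is a local first integral of $G'$, then $u\circ\psi_k$ is constant on the plaques of $G$, hence so is $u$. Thus $G=G'$.

In a foliated box the $\psi_k$ induce local diffeomorphisms of the leaf space. Suppose that two points of a smaller box have images on one plaque. Then $\psi_k^{-1}$ maps the segment joining the images to a path tangent to $G$ in the big box. So the induced maps are injective. The last claim is clear. $\Box$

**Remark 1.2.** A semi-algebraic function of finitely many smooth functions is smooth on a dense open set, as one sees by stratifying its domain. Suppose that a subspace of $T_{\mathbb C}U$ is attached at each point to the jets of some invariant distributions, in a coordinate-free way, and is given by such a function. Then it is an invariant distribution after shrinking.

The same holds for each member of a finite set of subspaces attached in this way. Indeed, we may pass to a subsequence along which $\psi_k$ induces a fixed bijection with the corresponding set for the partners.

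Let $G$ be a foliation, and let $\mathcal S$ be a finite family of distributions contained in $G$, stable under conjugation. A *symmetry* is a vector field $Y$ on a leaf of $G$ such that $[Y,F]\subset F$ for all $F\in\mathcal S$. We use coordinates $(t,w)$ in which the leaves are $t=\mathrm{const}$. In this section all jets are taken along the leaves.

**Definition 1.3.** A *characteristic pair* at $x$ consists of non-zero complex elements $\xi\in G_x^*$ and $v\in G_x$ with the following property. For every $r\ge1$ there is a complex formal symmetry at $x$ with leading term $\xi(w-w(x))^r\,v$.

We shall use Gabber's theorem [Ga]. Let $\mathcal D$ be a filtered $\mathbb Q$-algebra such that $\mathrm{gr}\,\mathcal D$ is commutative and noetherian, and let $\mathcal M$ be a $\mathcal D$-module with a good filtration. Then the radical of the annihilator of $\mathrm{gr}\,\mathcal M$, and each minimal prime over it, is closed under the Poisson bracket.

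**Proposition 1.4.** *Suppose that $\hat W=G$ for some $W\in\mathcal S$. After shrinking to a suitable box, the following hold.*

*(a) The characteristic pairs at $x$ are the solutions of finitely many equations $\sigma_j(x,\xi)v=0$, polynomial in $\xi$ and smooth in $x$. Their covectors span a subbundle $\Xi\subset G^*$ whose annihilator $H\subset G$ is involutive. Moreover, $\Xi$ is spanned by those of these covectors which do not vanish on $W$.*

*(b) Suppose $\Xi=0$. Then the real symmetries on the plaque $t$ form a finite-dimensional Lie algebra $\mathfrak g_t$, with a basis depending smoothly on $t$. Every symmetry on a connected open part of the plaque extends to it. There are integers $R>r\ge1$ such that:*

- *a symmetry is determined by its $r$-jet at any point;*
- *a vector field which satisfies the symmetry equations to order $R-1$ at a point has the same $(r+1)$-jet there as a symmetry.*

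**Proof.** Write the members of $\mathcal S$ locally as graphs. Let $A$ be the $\mathbb Q(i)$-algebra generated by their coefficients, the conjugates of these, and all their $w$-derivatives. Since $A$ is countable, there is a point $x_0$ lying on the boundary of the zero set of no element of $A$.

An element of $A$ vanishing at $x_0$ then vanishes near $x_0$. So the germs at $x_0$ of elements of $A$ form a domain. Its fraction field $\mathbb K$ is a differential field of smooth germs, embedded in $\mathbb C$ by evaluation at $x_0$.

The symmetry equations define a finitely generated module $\mathcal M$ over $\mathbb K[\partial_w]$. Complete them to a passive system, that is, to a Gröbner basis for a ranking compatible with the order (see [S]). This involves finitely many identities over $\mathbb K$, which therefore hold near $x_0$. At each nearby point the parametric derivatives of a formal solution can be prescribed freely. Hence the characteristic pairs are the solutions of the symbols $\sigma_j$ of the passive system.

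Let $J\subset\mathbb K[\xi]$ be the radical of the annihilator of $\mathrm{gr}\,\mathcal M$. Its non-zero complex zeros are the characteristic covectors at $x_0$. By Gabber's theorem, the linear forms in $J$, viewed as vector fields, span an involutive distribution $H$.

Also by Gabber's theorem, a minimal prime over $J$ which contains $W$ contains $\hat W=G$, and so defines the origin. Hence the characteristic covectors not vanishing on $W$ are Zariski dense among all characteristic covectors. This proves (a) at $x_0$.

By elimination of quantifiers, the assertions about spans depend only on which of finitely many elements of $\mathbb K$ vanish. So they hold near $x_0$ as well.

If $\Xi=0$, there are finitely many parametric derivatives; let $r\geq1$ bound their orders. The passive system is then a flat linear connection along the leaves, smooth in $t$. Each of its equations is a finite linear combination of derivatives of the original equations. This gives (b). $\Box$

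The proof of the next proposition uses the stabilization of jets of Killing fields, as in Gromov's theory of rigid structures [Gr2].

**Proposition 1.5.** *In the situation of Proposition 1.4(b), suppose that the members of $\mathcal S$ are invariant. Then, after localizing, the first derivatives of $\psi_k$ along $G$ converge uniformly to those of the identity.*

**Proof.** By Lemma 1.1, $\psi_k$ maps the plaque $t$ into a plaque $t_k(t)$. Apply Proposition 1.4 also to the partner family $\mathcal S'$, obtaining algebras $\mathfrak g'_t$. Then $\psi_k$ induces isomorphisms $\mathfrak g_t\to\mathfrak g'_{t_k(t)}$.

*Step 1. These isomorphisms and their inverses are bounded, locally uniformly in $t$.*

Otherwise there are bounded $Y_k\in\mathfrak g_{t^k}$, with $t^k$ convergent, such that $N_k=|\psi_{k*}Y_k|\to\infty$. We may assume that $Y_k'=\psi_{k*}Y_k/N_k$ converges to a non-zero symmetry $Y'$. We have
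$$\psi_k\circ\exp(sY_k/N_k)=\exp(sY'_k)\circ\psi_k .$$
In the limit we get $\exp(sY')=\mathrm{id}$ on an open part of the plaque for all small $s$, a contradiction. The inverses are treated in the same way.

Let $\Gamma$ be the group of $(R+1)$-jets of diffeomorphisms of the $w$-space fixing the origin. It acts algebraically on $R$-jets of families of distributions. Shrink so that the orbit of the $R$-jet of $\mathcal S'$ has the same dimension at all points. Arrange also that the centres $\mathfrak z_t\subset\mathfrak g_t$ and $\mathfrak z'_t\subset\mathfrak g'_t$ have smooth bases and orbits of constant dimension.

*Step 2. For each $x=(t,w)$ there are $\zeta_k\in\mathfrak z_t$, vanishing at $x$, such that the $(r+1)$-jets at $x$ of $\psi_k\circ\exp(-\zeta_k)$ are bounded.*

Let $s$, $s_k$, $s'$ be the $R$-jets of $\mathcal S$ at $x$, of $\mathcal S'$ at $\psi_k(x)$, and of $\mathcal S'$ at $x$. Let $g_k\in\Gamma$ be the jet of $\psi_k$ at $x$. Then $g_ks=s_k\to s'$.

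The boundary of the semi-algebraic set $\Gamma s$ consists of orbits of smaller dimension. Hence $s'\in\Gamma s$. Since orbits are locally closed, $g_k=b_kh_k$ with $b_k$ bounded and $h_k$ in the stabilizer $\Gamma_s$.

By Proposition 1.4(b), the real algebraic group $\Gamma_s$ preserves the space of $r$-jets of $\mathfrak g_t$ at $x$. This gives an algebraic homomorphism $\Gamma_s\to GL(\mathfrak g_t)$, which has closed image. By Step 1, the images of the $h_k$ are relatively compact. Therefore $h_k=c_kn_k$, with $c_k$ bounded and $n_k$ in the identity component of the kernel.

An element of the Lie algebra of the kernel has the $(r+1)$-jet of a symmetry $Z$ vanishing at $x$. For every $Y\in\mathfrak g_t$, the symmetry $[Z,Y]$ has zero $r$-jet at $x$, so it is zero. Thus $Z\in\mathfrak z_t$, and the $(r+1)$-jet of $n_k$ is that of some $\exp\zeta_k$.

*Step 3.* Choose leaf coordinates $(y,z)$ in which the fields $\partial/\partial z_j$ belong to $\mathfrak z_t$ and span the tangent spaces of its orbits. Then every element of $\mathfrak z_t$ has the form $\zeta(y)\cdot\partial_z$. Choose similar coordinates for $\mathcal S'$ in the target. Suppressing $t$, we have
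$$\psi_k(y,z)=\big(f_k(y),\,A_k(y)(z+u_k(y))\big).$$
By Step 1, $A_k^{\pm1}$ are bounded. Moreover, the entries of $A_k$ are bounded linear combinations of fixed smooth functions evaluated at $(t_k(t),f_k(y))$. Uniform convergence then shows that $u_k$ is bounded.

By Step 2, at each point the $(r+1)$-jets of $f_k$ and of $u_k-\zeta_k$ are bounded in $k$. Elements of $\mathfrak z_t$ are determined by their $r$-jets. Therefore
$$|j^{r+1}f_k|\le N,\qquad |\partial_y^{r+1}u_k|\le N(1+|j^ru_k|),$$
where $N$ depends on the point but not on $k$. By Baire's theorem, after shrinking, one $N$ serves for all points.

On a closed $y$-ball of radius $\delta$ we have the interpolation inequalities
$$\|\partial^ju\|\le c\,\big(\delta^{r+1-j}\|\partial^{r+1}u\|+\delta^{-j}\|u\|\big),\qquad j\le r .$$
For small $\delta$ they show that $j^{r+1}u_k$ is bounded. So the second derivatives of $\psi_k$ along $G$ are uniformly bounded, and the claim follows. $\Box$

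## 2. Exact embeddings of a ball in a cotangent bundle

Let $N$ be a closed manifold. A *generating family* of a Legendrian submanifold $\Lambda\subset J^1N$ is a function $\mathcal F(y,\eta)$ on $N\times\mathbb R^l$ with two properties:

- $0$ is a regular value of $\partial_\eta\mathcal F$;
- the map $(y,\eta)\mapsto(y,\partial_y\mathcal F,\mathcal F)$ identifies $\{\partial_\eta\mathcal F=0\}$ with $\Lambda$.

It is *linear at infinity* if it agrees with a non-zero linear function of $\eta$ outside a compact set.

We use the persistence theorem, which goes back to Chekanov [Ch] (see [JT], [ST] for this version). If a closed Legendrian submanifold has a generating family linear at infinity, then so does every Legendrian submanifold Legendrian isotopic to it. We apply this in $J^1\mathbb R^d$, by embedding a large cube in a torus.

**Proposition 2.1.** *Let $B\subset T^*\mathbb R^d$ be an open ball, and let $\pi:T^*\mathbb R^d\to\mathbb R^d$ be the projection. Let $\Phi_k:B\to T^*\mathbb R^d$ be smooth embeddings with $\Phi_k^*\lambda=\lambda+dS_k$. Suppose that $\pi\circ\Phi_k\to\pi$ and $S_k\to0$ uniformly on compact sets. Then for every $b\in B$ there are $b_k\to b$ with $\Phi_k(b_k)\to b$.*

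**Proof.** Translations preserve the hypotheses, with modified $S_k$. So we may assume that $b=0$ is the centre of $B$. For small $\delta>0$ consider the Legendrian sphere
$$\Lambda=\{(y,\,2\eta y,\,-\tfrac23\eta^3)\ :\ |y|^2+\eta^2=\delta^2\}\subset B\times\mathbb R .$$
It is generated by $\eta^3/3-(\delta^2-|y|^2)\eta$. We make this family linear at infinity by changing its $\eta$-derivative outside the ball $|y|^2+\eta^2\le\delta^2$, keeping it positive there.

Let $\Lambda_k$ be the image of $\Lambda$ under the contact embedding $(b,z)\mapsto(\Phi_k(b),z+S_k(b))$. The symplectic embeddings
$$b\mapsto s^{-1}(\Phi_k(sb)-\Phi_k(0))+s\Phi_k(0)$$
join $\Phi_k$ to a linear symplectic map, which can be joined to the identity. Lifting this path, we see that $\Lambda_k$ is Legendrian isotopic to $\Lambda$. Hence it has a generating family $\mathcal F$ linear at infinity.

Put $\Delta=\{|y|\le\delta/2\}$ and $\mu=\frac23\delta^3$. Over $\Delta$ the front of $\Lambda$ consists of the two sheets
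$$z=\pm\tfrac23(\delta^2-|y|^2)^{3/2}.$$
The lower sheet has height $-\mu$ at the centre and height between $-0.65\mu$ and $-0.64\mu$ on $\partial\Delta$.

Let $a=-2\mu$ and $c=-0.8\mu$. The front map of $\Lambda_k$ converges uniformly to that of $\Lambda$. So for large $k$ the function $\mathcal F_y=\mathcal F(y,\cdot)$ has no critical value

1. equal to $a$ or $0$, if $y\in\Delta$;
2. in $[c,0]$, if $y=0$;
3. in $[a,c]$, if $y$ is near $\partial\Delta$.

Let $y\in\Delta$ be a regular value of the projection of $\Lambda_k$. The image of the lower sheet has degree one over $\Delta$. Hence $\mathcal F_y$ has an odd number of critical points with values in $(a,0)$, all of them non-degenerate. It follows that $H_*(\mathcal F_y\le0,\mathcal F_y\le a)\neq0$.

By (1), these pairs form a trivial fibration over $\Delta$. Together with (2), this shows that the composition
$$H_*(\mathcal F_0\le c,\mathcal F_0\le a)\to H_*(\mathcal F\le c,\mathcal F\le a)\to H_*(\mathcal F\le0,\mathcal F\le a)$$
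is an isomorphism of non-zero groups. Here the last two pairs are taken over $\Delta$. So the middle group is non-zero.

Suppose that $\mathcal F$ has no critical point over $\Delta$ with value in $[a,c]$. By (3), it then has a gradient-like field on $\{a\le\mathcal F\le c\}$ which is tangent to the fibres near $\partial\Delta$ and constant at infinity. Its flow shows that the middle group is zero, a contradiction.

Thus $\Lambda_k$ contains a point $(y,0,z)$ with $|y|\le\delta/2$. This point is the image of a point of $\Lambda$. So for large $k$ there is $b_k$ such that $|b_k|$ and $|\Phi_k(b_k)|$ are $O(\delta)$. Since $\delta$ is arbitrary, the proposition follows. $\Box$

## 3. Invariant distributions without Cauchy characteristics

**Definition 3.1.** Let $R$ be an invariant distribution. A non-zero invariant distribution $V$ is a *contact complement* of $R$ if the following hold.

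(i) The distribution $X=V+[V,V]$ is involutive of rank $\operatorname{rk}V+1$, the form $L_V$ is non-degenerate, and $X\cap(V+R)=V$.

(ii) We have $V\cap\hat R=0$, and $[V,F]\subset V+F$ for every invariant $F\subset\hat R$. This includes those $F$ which are defined only after further localizing.

Let $W\ne0$ be a real invariant distribution with $C(W)=0$, and put $G=\hat W$. Let $\mathcal S\ni W$ be a finite conjugation-stable family of invariant distributions in $G$. Denote by $\mathfrak h_x$ the Lie algebra of complex endomorphisms of $G_x$ which preserve $F_x$ and $L_F$ for all $F\in\mathcal S$.

Among all localizations and all such families for which $\dim\mathfrak h_x$ is constant, choose one with this dimension minimal. Then shrink as in Proposition 1.4.

**Lemma 3.2.** *Let $F\subset G$ be an invariant distribution, possibly defined after further localizing, and let $(\xi,v)$ be a characteristic pair of $\mathcal S$.*

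*(a) If $\xi|_F\ne0$, then $v\in F$ and $L_F(v,\cdot)=\xi|_F\,\ell$ for some $\ell\in G/F$.*

*(b) If $\xi|_F=0$ and $v\notin F$, then $\xi$ vanishes on $F+[F,F]$.*

**Proof.** By minimality, adding $F$ and $\bar F$ to $\mathcal S$ does not change $\mathfrak h$ on a dense open set. By continuity, $\mathfrak h$ preserves $F$ and $L_F$ everywhere.

The endomorphism $a\mapsto\xi(a)v$ is the linear part of a formal symmetry vanishing at the point, so it lies in $\mathfrak h$. Hence $\xi(F)v\subset F$, and for $a,b\in F$ we have
$$\xi(L_F(a,b))\,v\equiv L_F(\xi(a)v,b)+L_F(a,\xi(b)v)\pmod F .$$
In case (a) the left side vanishes, and in case (b) the right side vanishes. Both claims follow. $\Box$

**Theorem 3.3.** *Let $W\ne0$ be a real invariant distribution with $C(W)=0$. After localizing, one of the following holds.*

*(a) The first derivatives of $\psi_k$ along $\hat W$ converge uniformly to those of the identity.*

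*(b) There is a real invariant distribution $W_1\subsetneq W$ with the following property. At each point, the map*
$$C(W_1)\to(W/W_1)^*,\qquad c\mapsto\theta(L_W(c,\cdot)),$$
*is surjective for all real $\theta\in(\hat W/W)^*$ outside a finite union of proper subspaces.*

*(c) There are a real invariant distribution $W_1$ and an invariant distribution $V$ such that either*

- *$W=V\oplus W_1$, with $V$ real and a contact complement of $W_1$; or*
- *$W=V\oplus\bar V\oplus W_1$, with $V$ a contact complement of $\bar V\oplus W_1$.*

**Proof.** If $\Xi=0$, then (a) holds by Proposition 1.5. Suppose $\Xi\neq0$.

Call a characteristic pair *proper* if $\xi|_W\ne0$. The covectors of proper pairs span $\Xi$. For a proper pair, Lemma 3.2 gives $v\in W$ and $L_W(v,\cdot)=\xi|_W\,\ell$, where $\ell\neq0$ because $C(W)=0$. For two proper pairs, skew-symmetry gives
$$\xi(v')\,\ell=-\xi'(v)\,\ell'. \tag{3.1}$$

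Call two proper pairs *adjacent* if $\xi(v')\ne0$. By (3.1) this relation is symmetric. It generates an equivalence relation, whose classes we denote by $\gamma$. Within a class the vectors $\ell$ are proportional, and we rescale the $v$'s so that they all equal one vector $\ell_\gamma$.

Let $\Xi_\gamma$ and $V_\gamma$ be the spans of the covectors and of the vectors of the class $\gamma$. We obtain a linear surjection $\Xi_\gamma\to V_\gamma$, $\xi\mapsto v_\xi$, characterized by
$$L_W(v_\xi,\cdot)=\xi|_W\,\ell_\gamma .$$
Also $\Xi_\gamma(V_{\gamma'})=0$ for $\gamma\ne\gamma'$.

Put $F=H+\sum_\gamma V_\gamma$. By Remark 1.2 we may assume that $F$ is a real invariant distribution. We claim that
$$H\subset C(F). \tag{3.2}$$
Since $H$ is involutive, it suffices to show that $L_F(v,H)=0$ for every proper pair $(\xi,v)$. If $\xi|_F\ne0$, this follows from Lemma 3.2(a), because $\xi|_H=0$. If $\xi|_F=0$, then (3.1) shows that $v\in H$.

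The annihilator of $F$ in $G^*$ is the sum of the spaces
$$\Xi_\gamma^0=\{\xi\in\Xi_\gamma:\ \xi(V_\gamma)=0\}.$$
If $\xi\in\Xi^0_\gamma$, then $v_\xi$ is $L_W$-orthogonal to all the spaces $V_{\gamma'}$. Hence $v_\xi\in H$.

*Case 1: $W\not\subset F$.* Put $W_1=W\cap F$. For $\xi\in\Xi_\gamma^0$ we have $v_\xi\in W_1$. Moreover $L_W(v_\xi,W_1)=0$, and $L_F(v_\xi,W_1)=0$ by (3.2). Thus $v_\xi\in C(W_1)$.

Finitely many such $\xi$ span $(W/W_1)^*$. The map in (b) sends $v_\xi$ to $\theta(\ell_\gamma)\xi|_W$. So it is surjective whenever $\theta$ is non-zero on the corresponding vectors $\ell_\gamma$.

*Case 2: $W\subset F$.* Now $\Xi^0_\gamma$ vanishes on $W$, so $L_W$ is non-degenerate on each $V_\gamma$. These spaces are mutually orthogonal, hence finite in number.

Each $V_\gamma$ is obtained from a single pair by repeatedly adjoining the vectors of adjacent pairs, and the span stabilizes after at most $\operatorname{rk}W$ steps. By Remark 1.2 we may therefore assume that the $V_\gamma$ are invariant distributions. Conjugation permutes them.

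Fix $V=V_\gamma$, and let $R$ be its $L_W$-orthogonal complement in $W$. Then $W=V\oplus R$, and $R$ is the common kernel of $\Xi_\gamma$ in $W$. Either $V$ and $R$ are real, or $\bar V\subset R$. Put $W_1=R\cap\bar R$. It remains to check the conditions of Definition 3.1.

For a pair of the class $\gamma$ we have $\xi|_V\ne0$. By Lemma 3.2(a), $L_V(v,\cdot)=\xi|_V\,\tilde\ell$, where $\tilde\ell\in G/V$ lifts $\ell_\gamma$. Skew-symmetry shows that adjacent pairs have the same $\tilde\ell$. Hence $X=V+[V,V]$ has rank $\operatorname{rk}V+1$, and $X\cap W=V$.

By Lemma 3.2(a) again, $L_X(v,\cdot)$ is a multiple of $\xi|_X$. It vanishes on $V$, so it is zero. Thus $V\subset C(X)$. Since $C(X)$ is involutive, $X=C(X)$. This proves (i).

Suppose that $\Xi_\gamma$ vanishes on an invariant distribution $F_1$. Then $V\cap F_1=0$ by non-degeneracy, so $\Xi_\gamma$ vanishes on $F_1+[F_1,F_1]$ by Lemma 3.2(b). Starting from $F_1=R$, we find that $\Xi_\gamma$ vanishes on $\hat R$, and that $V\cap\hat R=0$.

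Finally, let $F_1\subset\hat R$ be invariant. Lemma 3.2(a), applied to $V+F_1$, gives $L_{V+F_1}(V,F_1)=0$. This proves (ii). $\Box$

**Example 3.4.** Suppose that the minimal family is $\mathcal S=\{W\}$. A contact structure falls under (c), with $V=W$. The Cartan distribution on $J^1(\mathbb R^p,\mathbb R^q)$, $q\ge2$, falls under (b), with $W_1$ tangent to the fibres over $J^0$.

## 4. Splittings and the rigidity theorem

**Definition 4.1.** A *splitting* of a real invariant distribution $E$ is a decomposition
$$E=P_1\oplus\dots\oplus P_s\oplus W,\qquad s\ge0,$$
into real invariant distributions with the following property. Put $E_j=P_j\oplus\dots\oplus P_s\oplus W$ and $E_{s+1}=W$. For each $j\le s$, either

- $P_j=V_j$ is a contact complement of $R_j=E_{j+1}$; or
- $P_j=V_j\oplus\bar V_j$, where $V_j$ is a contact complement of $R_j=\bar V_j\oplus E_{j+1}$.

We write $X_j=V_j+[V_j,V_j]$.

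**Remark 4.2.** The following facts are immediate from Definition 3.1.

(a) We have $P_j\cap\hat E_{j+1}=0$. Hence $E\cap\hat E_j=E_j$ for all $j$, and $X_j\not\subset E$.

(b) Replacing $W$ by a smaller real invariant distribution gives a splitting of a smaller $E$.

(c) Let $C=C(W)$. Then $[V_j,C]\subset V_j+C$, hence $[X_j,C]\subset X_j+C$, and $X_j\cap C=0$. So $[C,E]\subset E$, and the splitting descends to a splitting on the leaf space of $C$. Condition (ii) persists, because invariant distributions on the leaf space pull back to invariant distributions.

We use two further results.

- Müller's theorem [M, Corollary 1.5]: if contact embeddings of a Darboux ball into a contact manifold of the same dimension converge uniformly on compact sets to a smooth embedding, then the limit is contact.
- Nirenberg's complex Frobenius theorem [N]: if $O$ and $O+\bar O$ are involutive of constant rank, then locally the annihilator of $O$ is spanned by $dt_i$ and $d\zeta_j$. Here the real functions $t_i$ and the real and imaginary parts of the $\zeta_j$ form part of a coordinate system.

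**Lemma 4.3.** *For any splitting, $P'_j=P_j$ for all $j$.*

**Proof.** We omit the index $j$. If $V$ is not real, then $[V,\bar X]\subset V+\bar X$ by (ii). So in both cases $X+\bar X$ is an invariant foliation. By Lemma 1.1 it equals its partner.

Suppose that $X\cap\bar X\ne0$. Then $P$ has corank one in $X+\bar X$, and it is a contact structure on each leaf. Choose Darboux coordinates for $P'$ depending smoothly on the leaf. The restrictions of the $\psi_k$ to a fixed leaf become contact embeddings into a standard contact space. Müller's theorem gives $P=P'$.

Suppose that $X\cap\bar X=0$. Then $X$ and $X'$ define complex structures on the leaves. By Nirenberg's theorem these have holomorphic coordinates depending smoothly on the leaf. In such coordinates the restrictions of the $\psi_k$ to a leaf are holomorphic, so they converge together with their derivatives. Hence $V=V'$. $\Box$

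Given a splitting, put
$$\Omega=\{\theta\in E^\perp:\ \theta|_{X_j}\ne0\ \text{ for all } j\}.$$
By Remark 4.2(a), $\Omega$ is open and dense in the real annihilator $E^\perp$.

**Lemma 4.4.** *After shrinking, there is a submersion $\varpi:U\to U_*$ with the following properties.*

*(a) $\ker d\varpi\subset P_1\oplus\dots\oplus P_s$, and $W$ projects isomorphically to a distribution $W_*$ on $U_*$.*

*(b) The map $\iota:\Omega\to W_*^\perp\subset T^*U_*$, which sends $\varpi^*\theta$ to $\theta$, is an open embedding with $\iota^*\lambda=\lambda$.*

**Proof.** We show how to remove $P_1$. Write $V,X,R$ for $V_1,X_1,R_1$, and put $O=\hat R$. By (ii), $X+O$ is involutive, so it equals $\hat E$.

If $V$ is real, then $O$ is a foliation. Otherwise $X\subset\bar O$, so $O+\bar O=\hat E$, and Nirenberg's theorem applies to $O$. In both cases the functions killed by $O$ are the functions of coordinates $(t,\zeta)$, where $t$ labels the leaves of $\hat E$. In the second case $\zeta$ is complex and these functions are holomorphic in $\zeta$. Call such functions *basic*.

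Call a section $a$ of $V$ *basic* if $[a,O]\subset O$. Since $[V,O]\subset V+O$ and $V\cap O=0$, the bundle $V$ has a basic frame. For a basic section $a$ and an invariant $F\subset O$ we have
$$[a,F]\subset(V+F)\cap O=F. \tag{4.1}$$

We claim that $V$ has an involutive Lagrangian subbundle $K$ spanned by basic sections. If $X\cap O=0$, then $V$ projects to a contact structure on the $\zeta$-space. The claim follows from the real or holomorphic Darboux theorem, with $t$ as a parameter.

Otherwise $X\cap O$ is spanned by a vector field $Z$, and $V$ projects onto the tangent bundle of the $\zeta$-space. For basic $a,b$ we have
$$[a,b]=c+\sigma(a,b)Z,$$
with $c$ basic. Normalize $Z$ so that one value of $\sigma$ equals $1$. By (4.1), both $Z$ and $\sigma(a,b)Z$ normalize $R$. Since $Z\notin R$, the function $\sigma(a,b)$ is basic.

In the same way $[a,Z]=\nu(a)Z$, with $\nu(a)$ basic. The Jacobi identity for $a,b,Z$ shows that $\nu$ is a closed $1$-form on the $\zeta$-space. After multiplying $Z$ by a basic function, we may assume that $\nu=0$. The Jacobi identity then shows that $\sigma$ is symplectic. Darboux's theorem again gives $K$.

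If $V$ is not real, then (4.1) and its conjugate give $[a,\bar b]\in V\cap\bar V=0$ for basic $a,b$. So in both cases $K+\bar K$ is a foliation. Let $U_1$ be its leaf space.

By (4.1), all invariant distributions contained in $\hat E_2$ descend to $U_1$. The projection is an immersion on the leaves of $\hat E_2$, so all bracket relations between these distributions are preserved.

The distribution $X$ also descends, to a bundle $X_*$ on $U_1$. The image of $V_x$ is a hyperplane in $X_*$. As $x$ moves along a fibre in the direction $a\in K$, or $a+\bar a$ in the complex case, the derivative of this hyperplane is $L_V(a,\cdot)$. This is non-zero for $a\neq0$. After shrinking, each fibre is therefore embedded in the projective space of hyperplanes.

A covector $\theta\in E_x^\perp$ descends to a covector on $U_1$ which annihilates the image of $E_2$. If $\theta|_X\neq0$, the kernel of the descended covector in $X_*$ is the hyperplane attached to $x$. So the descended covector determines $x$, and does so smoothly. Thus descent is an injective immersion between manifolds of equal dimension, and it preserves $\lambda$.

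We now repeat the construction for $P_2,\dots,P_s$. Each step uses only finitely many of the relations in Definition 3.1, and these hold on the successive quotients. $\Box$

We say that a real invariant distribution $E$ has *property* (R) if for every $\theta\in E'^\perp$ there are $\theta_k\in E'^\perp$ with
$$\theta_k\to\theta\qquad\text{and}\qquad\psi_k^*\theta_k\to\theta .$$
The set of covectors $\theta$ satisfying this condition is closed, so it suffices to check it on a dense set. Since $\psi_k^*\theta_k\in E^\perp$, property (R) implies $E'=E$.

**Proposition 4.5.** *Let $E$ have a splitting such that the first derivatives of $\psi_k$ along $\hat W$ converge uniformly to those of the identity. (This includes the case $W=0$.) Then $E$ has property* (R) *after shrinking.*

**Proof.** The hypothesis gives $W'=W$, so $E'=E$ by Lemma 4.3. The cotangent lifts $\Phi_k$ of the $\psi_k$ preserve $E^\perp$ and $\lambda$. They preserve $\Omega$ as well, because the foliations $X_j+\bar X_j$ equal their partners.

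Apply Lemma 4.4. Choose coordinates $(t,w)$ on $U_*$ in which the leaves of $\hat W_*$ are $t=\mathrm{const}$, and write covectors as $\tau\,dt+\eta\,dw$. Let $\mathcal P$ be the manifold of triples $(t,w,\eta)$ such that $\eta\,dw$ annihilates $W_*$. Then $W_*^\perp$ is the product of $\mathcal P$ with the $\tau$-space.

Let $\rho:\Omega\to\mathcal P$ be the submersion induced by $\iota$. It depends only on the base point of a covector and on its restriction to $\hat W$. By hypothesis, therefore,
$$\rho\circ\Phi_k^{\pm1}\to\rho \tag{4.2}$$
uniformly on every set whose base points stay in a compact part of $U$ and whose image under $\rho$ is relatively compact.

For $\theta$ in a dense subset of $\Omega$, the restriction of $d(\eta\,dw)$ to the sets $t=\mathrm{const}$ has constant rank near $\rho(\theta)$. Fix such a $\theta$. By Darboux's theorem with parameters, there are coordinates $(t,y,p,c)$ on a box $Q\subset\mathcal P$ centred at $\rho(\theta)$ such that
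$$\eta\,dw=p\,dy+dh+\mu\,dt$$
for some functions $h,\mu$ on $Q$. Define, on the part of $W_*^\perp$ lying over $Q$,
$$\kappa=(t,y;\ \tau+\mu,\ p)\in T^*\mathbb R^d .$$
This is a submersion, and $\lambda=\kappa^*\lambda+dh$. Its fibres are parametrized by $c$, and they are the leaves of the kernel of $d\lambda$.

Let $\Sigma:B\to\Omega$ be a section of $\kappa\iota$ through $\theta$, defined on a small ball. By (4.2), the maps
$$\bar\Phi_k=\kappa\,\iota\,\Phi_k\Sigma:\ B\to T^*\mathbb R^d$$
are defined for large $k$. They satisfy $\bar\Phi_k^*\lambda=\lambda+dS_k$, where $S_k=h\rho\Sigma-h\rho\Phi_k\Sigma$. Again by (4.2), $S_k\to0$ and $\pi\bar\Phi_k\to\pi$.

We check that $\bar\Phi_k$ is injective, if $B$ is small and $k$ is large. Suppose that $\theta_1,\theta_2\in\Sigma(B)$ satisfy $\kappa\iota\Phi_k\theta_1=\kappa\iota\Phi_k\theta_2$. Join $\iota\Phi_k\theta_1$ to $\iota\Phi_k\theta_2$ by the path $\gamma$ in a fibre of $\kappa$ along which $c$ is linear. Its projection to $Q$ stays near the centre.

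The path $\gamma$ is tangent to the kernel of $d\lambda$ on $W_*^\perp$. It is therefore a trajectory of the cotangent lift of a time-dependent section of $W_*$. Lift this section to a section of $W$, and let $\tilde\gamma$ be the trajectory of its cotangent lift starting at $\Phi_k\theta_1$. Then $\tilde\gamma$ is the pull-back of $\gamma$. Its base point stays near that of $\theta$, because $\varpi$ maps plaques of $\hat W$ diffeomorphically to plaques of $\hat W_*$.

We have $[W,P_j]\subset P_j+W$ and $[W,X_j]\subset X_j+W$. So the restrictions of $\tilde\gamma$ to $P_j$ and to $X_j$ obey homogeneous linear differential equations. Hence $\tilde\gamma$ stays in $\Omega$. Since $\iota$ is injective, $\tilde\gamma$ ends at $\Phi_k\theta_2$.

The path $\Phi_k^{-1}\tilde\gamma$ joins $\theta_1$ to $\theta_2$ and is tangent to the kernel of $d\lambda$ on $\Omega$. By (4.2) it lies over $Q$. So $\kappa\iota$ is constant along it, and $\theta_1=\theta_2$.

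Thus the $\bar\Phi_k$ are embeddings satisfying the hypotheses of Proposition 2.1. Put $b=\kappa\iota(\theta)$. We obtain $b_k\to b$ with $\bar\Phi_k(b_k)\to b$.

Let $\theta_k=\Phi_k\Sigma(b_k)$. Then $\psi_k^*\theta_k=\Sigma(b_k)\to\theta$. The base point of $\theta_k$ converges to that of $\theta$, and $\rho(\theta_k)\to\rho(\theta)$ by (4.2). The remaining coordinate $\tau$ converges because $\kappa\iota(\theta_k)\to b$. Hence $\theta_k\to\theta$. $\Box$

**Theorem 4.6.** *Every real invariant distribution has property* (R) *after localizing.*

**Proof.** Every real invariant $E$ has a splitting with $s=0$. We prove the theorem for all $E$ with a given splitting, by induction on the rank of $W$. The case $W=0$ is covered by Proposition 4.5.

Suppose that $C(W)\ne0$. Pass to its leaf space, using Lemma 1.1 and Remark 4.2(c). This lowers the rank of $W$. The covectors of $E'^\perp$ are pulled back from the leaf space, so property (R) lifts to $U$.

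Suppose that $C(W)=0$, and apply Theorem 3.3. In case (a) we use Proposition 4.5. In case (c) we obtain a new splitting of $E$, with one more summand and with $W_1$ in place of $W$, and the inductive hypothesis applies.

In case (b), put $\tilde E=P_1\oplus\dots\oplus P_s\oplus W_1$. By Remark 4.2(b) and the inductive hypothesis, we may assume that $\tilde E$ has property (R). In particular $\tilde E'=\tilde E$. The foliation $C=C(W_1)$ equals its partner, and $[C,\tilde E]\subset\tilde E$. So every covector of $\tilde E^\perp$ descends to the leaf space of $C$. Its pull-back to any other point of the same plaque again lies in $\tilde E^\perp$.

Let $\theta\in E'^\perp$ be a covector at $x$ for which the map of Theorem 3.3(b), formed with $W'$, is surjective. Such covectors are dense, by Remark 4.2(a). Choose $\theta_k\in\tilde E^\perp$ with $\theta_k\to\theta$ and $\psi_k^*\theta_k\to\theta$.

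Slide $\theta$ along its plaque, and restrict it to $W'/W'_1$. The derivative of this restriction in the direction $c\in C$ is $\theta(L_{W'}(c,\cdot))$. So the restriction vanishes at $x$ and has surjective derivative there. By the implicit function theorem, we can slide $\theta_k$ along its own plaque to a covector $\tilde\theta_k$ which annihilates $W'$ and is based at a point tending to $x$.

Then $\tilde\theta_k\in E'^\perp$ and $\tilde\theta_k\to\theta$. The covectors $\psi_k^*\tilde\theta_k$ and $\psi_k^*\theta_k$ descend to the same covector on the leaf space, and both their base points tend to $x$. Hence $\psi_k^*\tilde\theta_k\to\theta$. $\Box$

**Theorem 4.7.** *Let $D\subset TM$ and $\tilde D\subset T\tilde M$ be smooth subbundles, where $\dim M=\dim\tilde M$. Let $\varphi_k:M\to\tilde M$ be smooth open embeddings with $d\varphi_k(D_x)=\tilde D_{\varphi_k(x)}$ for all $x$. If $\varphi_k$ converges uniformly on compact sets to a smooth open embedding $\varphi$, then $d\varphi(D_x)=\tilde D_{\varphi(x)}$ for all $x$.*

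*In particular, $\mathrm{Diff}(M,D)$ is $C^0$-closed in $\mathrm{Diff}(M)$.*

**Proof.** Put $D'=\varphi^*\tilde D$. If $D'\ne D$, choose a relatively compact coordinate ball $U$ on which they differ at every point. For large $k$ the maps $\psi_k=\varphi^{-1}\varphi_k$ are defined on $U$, and they converge to the inclusion. The distribution $D$ is invariant for this sequence, with partner $D'$. By Theorem 4.6, $D=D'$ on a non-empty open subset of $U$, a contradiction. $\Box$

**Corollary 4.8.** *The group of diffeomorphisms of $M$ preserving any one of the following structures is $C^0$-closed in $\mathrm{Diff}(M)$:*

*(a) a family of distributions, each preserved individually;*

*(b) a distribution $D$ together with a smooth section $\alpha$ of $D^*$;*

*(c) a smooth affine subbundle $f+D\subset TM$, that is, a control-affine system of constant rank considered up to feedback.*

**Proof.** Part (a) follows at once from Theorem 4.7. For (b) and (c), apply the theorem to the maps $\varphi_k\times\mathrm{id}$ of $M\times\mathbb R$. In case (b) use the distribution $\{(v,\alpha(v)):v\in D\}$. In case (c) use the distribution spanned by $D$ and $f+\partial/\partial s$, where $s$ is the coordinate on $\mathbb R$. $\Box$
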